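\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=black, citecolor=black}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{subsection}

\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathfrak R}
\newcommand{\NE}{\overline{NE}}

\title{Numerical boundedness of Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 MSC: 14J45, 14J10, 14E30, 14D06, 14C20.}

\begin{document}

\begin{abstract}
We prove an analogue, for Fano fibrations, of the boundedness theorems of Kleiman and Maruyama
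for sheaves. Fano fibrations of given dimension, with $\epsilon$-lc total space and base of
bounded degree, form a bounded family once their anti-canonical intersection numbers are
bounded from below and their instability along a very general curve of the base is bounded
from above. For Mori fibre spaces two intersection numbers suffice. If the general fibres are
K-stable, then the condition on instability is not needed. Neither flatness nor any
condition on the special fibres is assumed.
\end{abstract}

\maketitle

\tableofcontents


\section{\bf Introduction}

All varieties are defined over the complex numbers.
A moduli theory starts from a boundedness theorem, which says that the objects with given
numerical invariants are parametrised by a scheme of finite type. There are two classical
models for such a theorem:
\begin{itemize}
\item polarised manifolds of given dimension are bounded by the first two coefficients of the
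Hilbert polynomial \cite{KMat};

\item torsion free sheaves on a polarised manifold are bounded by the Hilbert polynomial
together with the maximal slope, and for reflexive sheaves the Chern classes beyond $c_2$ can be
ignored \cite{Kleiman}\cite{Maruyama}\cite{Langer}.
\end{itemize}

The uniruled varieties produced by the minimal model program are Fano fibrations $X\to Z$,
and they lie between these two models. The divisor $-K_X$ polarises the fibres but usually not $X$.
If $Z$ is a point, then a bound on the singularities already gives boundedness \cite{B-BAB}.
If $\dim Z>0$, then the fibration can be twisted along the base, as a vector bundle can.
Jiang \cite{Jiang} and Birkar \cite{B-CY} measure the twisting by a global positivity condition:
by \cite{B-CY}, the $\epsilon$-lc Fano fibrations over a bounded base are bounded provided that
$-K_X$ becomes ample after adding the pullback of a divisor of bounded degree. This condition is
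not preserved by deformation, and checking it requires knowledge of all the curves on $X$,
including those lying over the worst points of $Z$. This leaves the following problem.

\smallskip

{\bf Problem.}
{\it Can Fano fibrations be bounded by intersection numbers and a stability condition,
in the way that sheaves are?}

\smallskip

A statement of this kind is needed for any moduli theory of stable Fano fibrations, for
instance in the sense proposed by Dervan and Sektnan \cite{DS}; see \cite{HH} for Calabi-Yau
fibrations over curves. We give a positive answer, for bases and fibres of any dimension.
We begin with the objects and their invariants.

\begin{defn}\label{d-fib}
Fix natural numbers $d,r$, a real number $\epsilon>0$, and a finite set $\RR\subset[0,1]\cap\Q$.
By a \emph{$(d,r,\epsilon,\RR)$-Fano fibration} we mean a pair $(X,\Delta)$, a contraction
$f\colon X\to Z$, and a divisor $A$ on $Z$, where
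\begin{itemize}
\item $(X,\Delta)$ is projective and $\epsilon$-lc, and $\dim X\le d$,

\item the non-zero coefficients of $\Delta$ lie in $\RR$,

\item $L:=-(K_X+\Delta)$ is ample over $Z$, and

\item $A$ is very ample of degree $A^{\dim Z}\le r$.
\end{itemize}
We write $(X,\Delta)\to Z$ for short, and we always put
$$
F=f^*A,\qquad b=\dim Z,\qquad e=\dim X-\dim Z.
$$
\end{defn}

\begin{defn}\label{d-invariants}
Assume $b>0$. The \emph{Segre numbers} of the fibration are
$$
s_i=L^{e+i}\cdot F^{b-i},\qquad 0\le i\le b.
$$
Let $C\subseteq Z$ be the intersection of $b-1$ very general members of $|A|$ (so $C=Z$ if $b=1$).
The \emph{instability} of the fibration is
$$
\tau=\sup\{t\in\Q \mid \mbox{the restriction of $L-tF$ to $f^{-1}C$ is big}\}.
$$
\end{defn}

The number $s_0$ is the degree of $Z$ times the volume of a general log fibre. It is positive,
and it is bounded by \cite{B-BAB}. If $X$ is the projectivisation of a vector bundle, then $s_2$
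records the discriminant of the bundle and $\tau$ records its maximal slope on $C$; see Section 2.\\

{\textbf{\sffamily{Boundedness in terms of Segre numbers.}}}
Our main result is the following.

\begin{thm}\label{t-main}
Fix $d,r,\epsilon,\RR$ as in \ref{d-fib} and a natural number $c$. There is a natural number $k$,
depending only on these data, with the following property. Let $(X,\Delta)\to Z$ be a
$(d,r,\epsilon,\RR)$-Fano fibration with $b>0$ such that
\begin{itemize}
\item $\tau\le c$, and

\item $s_i\ge -c$ for $1\le i\le b$.
\end{itemize}
Then $L+kF$ is ample. Moreover, these pairs $(X,\Delta)$ form a log bounded family.
\end{thm}

The hypotheses are also necessary for the ampleness statement (Proposition \ref{p-converse}).
The morphism $f$ need not be flat or equidimensional, and it may be birational.
Of the fibres which do not lie over $C$, the hypotheses see only their
contribution to the numbers $s_i$.\\

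{\textbf{\sffamily{Two numbers suffice for Mori fibre spaces.}}}
A prime divisor on $X$ is \emph{exceptional over $Z$} if its image has codimension at least two
in $Z$. Absence of such divisors plays the role that reflexivity plays in Maruyama's theorem.

\begin{thm}\label{t-two}
Fix $d,r,\epsilon,\RR$ as in \ref{d-fib} and a natural number $c$. The conclusions of Theorem
\ref{t-main} hold for the $(d,r,\epsilon,\RR)$-Fano fibrations with $b>0$ such that
\begin{itemize}
\item no prime divisor on $X$ is exceptional over $Z$,

\item $\tau\le c$, and

\item $s_i\ge -c$ for $1\le i\le \min\{2,b\}$.
\end{itemize}
\end{thm}

The first condition holds for equidimensional fibrations, for small contractions, and for
$\Q$-factorial Mori fibre spaces. In all these cases $s_3,\dots,s_b$ therefore take only finitely
many values once $\tau,s_1,s_2$ are bounded.\\

{\textbf{\sffamily{Fibrations with K-stable general fibres.}}}
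Stability of a general fibre makes the condition on $\tau$ redundant.

\begin{thm}\label{t-K-stable}
Fix $d,r,\epsilon,\RR$ as in \ref{d-fib} and a natural number $c$. Consider the
$(d,r,\epsilon,\RR)$-Fano fibrations $(X,\Delta)\to Z$ with $b,e>0$ such that
\begin{itemize}
\item the general log fibres are K-stable, and

\item $s_i\ge -c$ for $1\le i\le b$.
\end{itemize}
Then the $(X,\Delta)$ form a log bounded family. If no prime divisor on $X$ is exceptional over $Z$,
then the inequalities are needed only for $i\le 2$.
\end{thm}

Thus terminal Mori fibre spaces of given dimension over a given polarised base, with K-stable
general fibre, are bounded by at most two intersection numbers. These numbers are constant in
$\Q$-Gorenstein families.

When $Z$ is a curve, $-s_1$ is the degree of the CM line bundle up to a bounded error, and the
theorem is a Northcott property for this degree. That case follows quickly from a nefness
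theorem of Codogni and Patakfalvi \cite{CP} combined with \cite{B-CY}. For families all of
whose fibres are K-stable one can also appeal to the positivity of the CM line bundle on the
moduli space \cite{XZ}. The new content of Theorem \ref{t-K-stable} is the case $\dim Z\ge 2$
with arbitrary special fibres, where neither tool is enough.\\

{\textbf{\sffamily{The method.}}}
We cut $X$ by a general member $G$ of $|F|$ and pass ampleness from $G$ to $X$.
For sheaves, one does this by showing that a certain first cohomology group drops in dimension at each
twist until it vanishes; the argument goes back to Mumford \cite[Lecture 14]{Mumford-lectures}
and Kleiman \cite{Kleiman}. It does not apply as it stands, because we have no bound on the Cartier
index of $L$, and intersection numbers control the cohomology of $mL$ only as $m\to\infty$.

What survives is an approximate statement: after a bounded twist, the sections on $G$ which fail
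to extend to $X$ have small relative dimension. The extendable sections then include a product of
a general section with a section of small degree. A lower bound on lc thresholds
\cite{B-BAB}\cite{B-CY} shows that this product has mild singularities. Extending it gives a
pair on $X$ which is klt outside finitely many fibres. The bound on the length of extremal rays then
yields ampleness; this last device is due to Jiang \cite[Lemma 3.2]{Jiang} and Birkar
\cite[Proposition 5.2]{B-CY}.


\section{\bf Further results and remarks}

{\textbf{\sffamily{The converse.}}}
Theorem \ref{t-main} characterises the fibrations with bounded ampleness threshold.

\begin{prop}\label{p-converse}
Fix $d,r,\epsilon,\RR$ as in \ref{d-fib} and a natural number $k$. There is $c$, depending only on
these data, such that every $(d,r,\epsilon,\RR)$-Fano fibration with $b>0$ and $L+kF$ ample satisfies
$\tau\le c$ and $|s_i|\le c$ for all $i$.
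\end{prop}
\smallskip

{\textbf{\sffamily{Small contractions.}}}
For a small contraction the invariants in Theorem \ref{t-two} can be read off from the target,
so no numerical hypothesis remains.

\begin{cor}\label{c-small}
Fix natural numbers $d,r$ and a real number $\epsilon>0$. Consider the small birational contractions
$X\to Z$ where $X$ is projective and $\epsilon$-lc of dimension $d$, $-K_X$ is ample over $Z$, and $Z$
carries a very ample divisor of degree at most $r$. Then the $X$ form a bounded family.
\end{cor}

The corollary can also be approached through the local klt complements of \cite{klt-compl}, which
we do not use. Boundedness of Fano fibrations near a single fibre is studied in \cite{germs}.\\

{\textbf{\sffamily{Projective bundles.}}}
Let $Z$ be smooth, let $\mathcal E$ be a vector bundle on $Z$, and take $X=\PP(\mathcal E)$ and
$\Delta=0$. Once $Z,A$ and the rank are fixed, $s_1$ is fixed, $s_2$ is a decreasing affine function
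of the degree of the discriminant of $\mathcal E$, and $\tau$ is an increasing affine function of
$\mu_{\max}(\mathcal E|_C)-\mu(\mathcal E|_C)$. So for these fibrations Theorem \ref{t-two} is
Maruyama's theorem \cite{Maruyama} for bundles in characteristic zero, up to twisting by line bundles.\\

{\textbf{\sffamily{The role of the hypotheses.}}}
Each of the following sequences $X_n\to Z$ is unbounded. In each case $\Delta=0$, $Z$ is a projective
space, and $A$ is a hyperplane.
\begin{enumerate}
\item The Hirzebruch surfaces $\mathbb F_n\to\PP^1$ have $s_1=8$ and $\tau=n+2$. So the bound on $\tau$
is needed in \ref{t-main}, and K-stable cannot be weakened to K-polystable in \ref{t-K-stable}.

\item Blowing up $\PP^1\times\PP^1\to\PP^1$ at $n$ points in distinct fibres gives $\tau\le 2$ and
$s_1=8-n$.

\item For a stable rank two bundle on $\PP^2$ with $c_1=0$ and $c_2=n$, the projectivisation has
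$\tau=3$, $s_1=12$ and $s_2=54-8n$. So $s_2$ is needed in \ref{t-two}.

\item The blowup of $\PP^b$ at $n$ points, $b\ge2$, has $\tau=b+1$ and $s_i=(b+1)^i$ for $i<b$. So $s_b$ is needed
in \ref{t-main}, and exceptional divisors must be excluded in \ref{t-two}.

\item The quotient of $\PP^1\times\PP^1$ by the diagonal action of the $n$-th roots of unity is a klt
Fano fibration over $\PP^1$ with $\tau=\frac2n$ and $s_1=\frac8n$. So $\epsilon$-lc cannot be weakened to klt.
\end{enumerate}

For fibres that are not K-stable, the bound on $\tau$ is our stability condition. We do not prove that
it follows from semistability in the sense of \cite{DS}, and we do not construct moduli spaces.\\

{\textbf{\sffamily{Plan of the paper.}}}
Section 3 collects the results we quote and proves Proposition \ref{p-converse}. Section 4 contains the
passage from a hyperplane section to the total space. Theorems \ref{t-main} and \ref{t-two} and Corollary
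\ref{c-small} are proved in Section 5, and Theorem \ref{t-K-stable} in Section 6.


\section{\bf Preliminaries}

\subsection{Conventions}\label{ss-conventions}
We follow \cite{KM} for pairs and their singularities. A pair is \emph{$\epsilon$-lc} if all its log
discrepancies are at least $\epsilon$. A \emph{contraction} is a projective morphism $f\colon X\to Z$ with
$f_*\OO_X=\OO_Z$. A set of projective pairs $(X,\Delta)$ is \emph{log bounded} if the couples
$(X,\Supp\Delta)$ are fibres of finitely many projective families. Within a proof, a number is called
\emph{bounded} if it is bounded in terms of the data fixed in the statement. We write $H^i(W,D)$ for the
cohomology of the restriction of a Cartier divisor $D$ to $W$. The phrase ``$m$ sufficiently divisible''
includes ``$m$ sufficiently large'', and such an $m$ is never required to be bounded.

We will use the following remark. Suppose $L$ is ample over $Z$, $F$ is the pullback of an ample divisor,
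and $L+aF$ is nef. Then $L+a'F$ is ample for every $a'>a$, because $L+a''F$ is ample for $a''\gg0$.

\subsection{Fibrations with a global degree bound}
We need the following results of Birkar. They include the case when $Z$ is a point, where they go back to
\cite{B-BAB}.

\begin{thm}[{\cite[Theorems 1.3 and 1.6, Lemma 5.4, Proposition 5.8]{B-CY}}]\label{t-Birkar}
Fix $d,r,\epsilon,\RR$ as in \ref{d-fib}. There are natural numbers $l_0,p,v$ and a real number $t>0$,
depending only on these data, with the following property. Let $(X,B)$ be a projective $\epsilon$-lc pair of
dimension at most $d$, and let $f\colon X\to Z$ be a contraction with $X$ of Fano type over $Z$ and
$K_X+B\sim_\R f^*D$. Let $A$ be very ample on $Z$, with $A^{\dim Z}\le r$ and $A-D$ ample. Let
$0\le\Delta\le B$ have its non-zero coefficients in $\RR$. Then
\begin{enumerate}
\item $(X,\Delta)$ lies in a log bounded family depending only on $d,r,\epsilon,\RR$;

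\item if $P\ge0$ is $\R$-Cartier and $f^*A+B-P$ is pseudo-effective, then $(X,B+tP)$ is klt;

\item if $-(K_X+\Delta)$ is ample over $Z$, then $p(l_0f^*A-K_X-\Delta)$ is very ample;

\item $\vol(l_0f^*A-K_X)\le v$.
\end{enumerate}
\end{thm}

We use this theorem only through the next lemma.

\begin{lem}\label{l-package}
Fix $d,r,\epsilon,\RR$ as in \ref{d-fib} and an integer $k\ge0$. There are natural numbers $l>k$, $p$, $v$
and a rational number $\alpha\in(0,1)$, depending only on these data, with the following property. Let
$(X,\Delta)\to Z$ be a $(d,r,\epsilon,\RR)$-Fano fibration with $L+kF$ ample, and put $N=L+lF$. Then
\begin{enumerate}
\item $(X,\Delta)$ lies in a log bounded family depending only on $d,r,\epsilon,\RR,k$;

\item $pN$ is very ample;

\item $0\le N^{\dim X-i}\cdot F^i\le v$ for $0\le i\le\dim X$;

\item $(X,\Delta+\alpha P)$ is klt whenever $0\le P\sim_\Q N$.
\end{enumerate}
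\end{lem}
\begin{proof}
Choose a general $0\le B'\sim_\Q L+kF$ with small coefficients, so that $(X,B:=\Delta+B')$ is
$\frac{\epsilon}{2}$-lc. We have $K_X+B\sim_\Q kF$. So Theorem \ref{t-Birkar} applies with $(k+1)A$,
$(k+1)^dr$ and $\frac\epsilon2$ in place of $A$, $r$ and $\epsilon$. Let $l_0,p,v,t$ be the resulting numbers
and put $l=l_0(k+1)$. This gives (1) and (2), and also
$$
N^{\dim X}=\vol(N)\le\vol(lF-K_X)\le v.
$$
Since $l>k$, both $F$ and $N-F$ are nef, and (3) follows.

If $0\le P\sim_\Q N$, then
$$
(k+1)F+B-\frac1{l_0}P\sim_\Q\Delta+\Big(1-\frac1{l_0}\Big)(L+kF)+\frac{k}{l_0}F
$$
is pseudo-effective. Hence $(X,B+\frac t{l_0}P)$ is klt, and (4) holds for any rational
$\alpha\in(0,1)$ with $\alpha\le\frac t{l_0}$.
\end{proof}

\begin{proof}(of Proposition \ref{p-converse})
Take $l,p,v,N$ from Lemma \ref{l-package}. Expanding $L=N-lF$ gives $|s_i|\le(1+l)^dv$.
Suppose that $L-tF=N-(l+t)F$ is big on $f^{-1}C$. Intersecting with $N^e$ we get
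$$
(l+t)\,N^e\cdot F^b\le N^{e+1}\cdot F^{b-1}\le v.
$$
Since $(pN)^e\cdot F^b$ is a positive integer, $t\le p^dv$.
\end{proof}

\subsection{The cone theorem for arbitrary pairs}

\begin{thm}[{\cite[Theorem 1.1]{Fujino}}]\label{t-cone}
Let $X$ be a normal projective variety and $\Gamma\ge0$ a $\Q$-divisor with $K_X+\Gamma$ $\Q$-Cartier.
Let $\NE(X)_{\rm Nlc}$ be the image in $\NE(X)$ of the cone of curves of the non-lc locus of $(X,\Gamma)$. Then
$$
\NE(X)=\NE(X)_{K_X+\Gamma\ge0}+\NE(X)_{\rm Nlc}+\sum R_j,
$$
where each $R_j$ is a ray spanned by a curve $C_j$ with $0<-(K_X+\Gamma)\cdot C_j\le2\dim X$.
\end{thm}

\subsection{Sections by hyperplanes of the base}\label{ss-flag}
Let $(X,\Delta)\to Z$ be a $(d,r,\epsilon,\RR)$-Fano fibration with $b>0$. Choose very general
$H_1,\dots,H_b\in|A|$ and put
$$
Z_j=H_1\cap\dots\cap H_j,\qquad X_j=f^{-1}Z_j,\qquad\Delta_j=\Delta|_{X_j},
$$
with $Z_0=Z$ and $X_0=X$. Then $X_{j+1}$ is a member of $|F|$ on $X_j$, and adjunction gives
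\begin{equation}\label{e-adjunction}
-(K_{X_j}+\Delta_j)\sim_\Q(L-jF)|_{X_j}.
\end{equation}
By Bertini's theorem, $(X_j,\Delta_j)\to Z_j$ is a $(d,r,\epsilon,\RR)$-Fano fibration for $j<b$, and
$(X_b,\Delta_b)$ is a disjoint union of at most $r$ such fibrations over points. The variety $X_{b-1}$ is
the $f^{-1}C$ of Definition \ref{d-invariants}. By semicontinuity, the volume of $L-tF$ on it does not
depend on the very general choice, so $\tau$ is well defined.

For any Cartier divisor $D$ on $X$ and any $j<b$ we have the exact sequence
\begin{equation}\label{e-restriction}
0\to\OO_{X_j}(D-F)\to\OO_{X_j}(D)\to\OO_{X_{j+1}}(D)\to0.
\end{equation}

\begin{lem}\label{l-fibre-dim}
In the setting of \ref{ss-flag}, suppose that no prime divisor on $X$ is exceptional over $Z$. If
$\dim Z_j\ge2$, then every fibre of $X_j\to Z_j$ has dimension at most $\dim X_j-2$.
\end{lem}
\begin{proof}
We have $\dim X_j-1=e+b-j-1>e$. Let $T$ be an irreducible component of the closed set of points of $Z$ whose
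fibre has dimension at least $e+b-j-1$. Then $T\ne Z$, so
$$
\dim T+e+b-j-1\le\dim f^{-1}T\le e+b-1.
$$
Thus $\dim T\le j$. If $\dim T=j$, then $f^{-1}T$ contains a prime divisor. That divisor is exceptional
over $Z$ because $j\le b-2$, a contradiction. Hence $\dim T<j$, and $T$ does not meet $Z_j$.
\end{proof}


\section{\bf Extending ampleness from a hyperplane section}

The next proposition is the inductive step in the proofs of both \ref{t-main} and \ref{t-two}.

\begin{prop}\label{p-extension}
Fix natural numbers $d,l,p,h$ and a rational number $\alpha\in(0,1)$. There is a natural number $k$,
depending only on these numbers, with the following property. Let $(X,\Delta)\to Z$ be a Fano fibration as in
\ref{d-fib}, with $b>0$ and $2\le n:=\dim X\le d$. Let $G$ be the pullback of a general member of $|A|$, and put
$\Delta_G=\Delta|_G$ and $N=L+lF$. Assume that
\begin{itemize}
\item[(a)] $pN|_G$ is very ample,

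\item[(b)] on each connected component of $G$, the pair $(G,\Delta_G+\alpha P)$ is klt whenever
$0\le P\sim_\Q N|_G$, and

\item[(c)] $h^1(X,mN)\le hm^n$ for all sufficiently divisible $m$.
\end{itemize}
Then $L+kF$ is ample.
\end{prop}

\begin{proof}
Put
$$
\theta=\frac1{d!}\Big(\frac{\alpha}{4p}\Big)^d,\qquad w=\Big\lceil\frac h\theta\Big\rceil,\qquad k=2(l+w+d)+1.
$$
Fix a sufficiently divisible $m>4$ such that $m':=\frac{\alpha m}{4}$ is an integer, $m$ and $m'$ are multiples of
$p$, and $mN$ and $m'N$ are Cartier.\\

\emph{Step 1.}
\emph{We find a twist for which few sections on $G$ fail to extend.}
For $t\ge1$ let $q_t$ be the dimension of the cokernel of the restriction map
$$
\rho_t\colon H^0(X,mN+tF)\to H^0(G,mN+tF).
$$
Since $N|_G$ is ample and $F$ is nef, Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz} allows us to assume
that $H^1(G,mN+tF)=0$ for all $t\ge0$. The restriction sequence then gives
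$$
q_t=h^1(X,mN+(t-1)F)-h^1(X,mN+tF).
$$
Summing over $t$ and using (c),
$$
\sum_{t=1}^{wm}q_t\le h^1(X,mN)\le hm^n.
$$
So we can fix $t$ with $1\le t\le wm$ and $q_t\le\theta m^{n-1}$.

On the other hand, $pN|_G$ is very ample and $\dim G=n-1$, so
$$
h^0(G,m'N)\ge\binom{m'/p+n-1}{n-1}>\frac{(m'/p)^{n-1}}{(n-1)!}\ge\theta m^{n-1}.
$$
Therefore $q_t<h^0(G,m'N)$.\\

\emph{Step 2.}
\emph{We construct a divisor on $X$ whose restriction to a component of $G$ has mild singularities.}
The linear system $|((m-m')N+tF)|_G|$ is base point free. Let $\sigma$ be a general section of it and let $S$ be
the divisor of $\sigma$. The subspace
$$
\sigma\cdot H^0(G,m'N)\subseteq H^0(G,mN+tF)
$$
has dimension $h^0(G,m'N)>q_t$. Hence it meets the image of $\rho_t$ in a non-zero element $\sigma\sigma'$.
Choose a connected component $G_0$ of $G$ on which $\sigma'$ is not identically zero. If $b\ge2$, then $G_0=G$.
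If $b=1$, then $G_0$ is a fibre of $f$. In both cases $G_0$ is the pullback of an ample divisor on $Z$.

Let $D\in|mN+tF|$ be the divisor of a section restricting to $\sigma\sigma'$, and put $\Theta=\frac2mD$. Then $G_0$
is not a component of $D$, and on $G_0$ we have
$$
D|_{G_0}=S+D'\quad\mbox{with}\quad0\le D'\sim m'N|_{G_0}.
$$
The pair $(G_0,\Delta_G+\frac4mS)$ is klt because $S$ is general and $m>4$. The pair $(G_0,\Delta_G+\frac4mD')$ is
klt by (b), because $\frac4mD'=\alpha\cdot\frac1{m'}D'$. Taking the average of the two boundaries shows that
$(G_0,(\Delta+\Theta)|_{G_0})$ is klt.\\

\emph{Step 3.}
\emph{We locate the non-klt locus of $(X,\Delta+\Theta)$.}
By inversion of adjunction \cite[Theorem 5.50]{KM}, $(X,G_0+\Delta+\Theta)$ is plt near $G_0$. Hence
$(X,\Delta+\Theta)$ is klt near $G_0$. The image in $Z$ of its non-klt locus is thus a closed subset disjoint from
an ample divisor. So this image is finite.\\

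\emph{Step 4.}
\emph{We apply the cone theorem.}
The divisor
$$
M:=K_X+\Delta+\Theta\sim_\Q-L+2N+\frac{2t}mF=L+\Big(2l+\frac{2t}m\Big)F
$$
is ample over $Z$. We claim that $M+2nF$ is nef, and we check this on each term of the decomposition in Theorem
\ref{t-cone}, taking $\Gamma=\Delta+\Theta$. On the first term it holds because $F$ is nef. On the second it holds
because, by Step 3, the non-lc locus lies in finitely many fibres, on which $M$ is ample. Finally, a curve $C_j$
satisfies $M\cdot C_j<0$, so it is not contracted by $f$. Then $F\cdot C_j\ge1$, and
$$
(M+2nF)\cdot C_j\ge-2n+2n=0.
$$
This proves the claim. Since $t\le wm$ and $n\le d$, the divisor $L+2(l+w+d)F$ is nef. By \ref{ss-conventions},
$L+kF$ is ample.
\end{proof}


\section{\bf Boundedness of Fano fibrations}

To apply Proposition \ref{p-extension} we have to verify its condition (c). We do this in two ways.
The first uses the Segre numbers. The second works when the base has dimension at least three and there are
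no exceptional divisors.

\subsection{Vanishing of higher cohomology}

\begin{lem}\label{l-higher}
In the setting of \ref{ss-flag}, let $j<b$, let $u$ be an integer, and suppose that $N=L+uF$ is ample on $X_{j+1}$.
Then for all sufficiently divisible $m$,
$$
h^1(X_j,mN)=h^0(X_j,mN)-\chi(X_j,mN).
$$
\end{lem}
\begin{proof}
We show that $H^i(X_j,mN)=0$ for $i\ge2$. By Fujita's vanishing theorem we may assume that $mN+tF$ has no higher
cohomology on $X_{j+1}$ for any $t\ge0$. By \eqref{e-restriction}, for $i\ge2$ the group $H^i(X_j,mN+tF)$ is then
independent of $t\ge0$. Since $N$ is ample over $Z_j$, we may also assume that $\OO_{X_j}(mN)$ has no higher direct
images on $Z_j$. So the group vanishes for $t\gg0$, by Serre vanishing on $Z_j$.
\end{proof}

\subsection{A linear Enriques-Severi bound}
The next lemma is an effective version of a vanishing statement for divisors which are ample on a complete
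intersection; compare K\"uronya \cite{Kuronya}.

\begin{lem}\label{l-ES}
Let $g\colon W\to T$ be a morphism of projective varieties, where $W$ is normal of dimension $n\ge2$ and all fibres
of $g$ have dimension at most $n-2$. Let $F$ be the pullback of a very ample divisor on $T$, let $M$ be very ample
on $W$, and put $q=(nM)^{n-1}\cdot F$. Then
$$
H^1(W,aM-tF)=0\quad\mbox{for all integers $a\ge0$ and $t>qa$.}
$$
\end{lem}
\begin{proof}
\emph{Step 1.}
\emph{We cut down to a surface which is finite over $T$.}
Embed $W$ by $|M|$. Put $W_0=W$, and for $i<n-2$ let $W_{i+1}$ be the intersection of $W_i$ with a general
hypersurface of degree $n$. Each $W_i$ is a normal variety.

We claim that the fibres of $W_i\to T$ have dimension at most $n-2-i$. Suppose that this holds for some $i<n-2$.
Containing a given subvariety of positive dimension imposes at least $n+1$ conditions on hypersurfaces of degree $n$.
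So, for each point of $g(W_i)$, the hypersurfaces containing an $(n-2-i)$-dimensional component of its fibre form
a set of codimension at least $n+1$. As $\dim g(W_i)\le n$, a general hypersurface contains no such component of any
fibre. This proves the claim. In particular the surface $\Sigma=W_{n-2}$ is finite over $T$.\\

\emph{Step 2.}
\emph{We show that $qF-nM$ is nef on $\Sigma$.}
The divisor $F|_\Sigma$ is ample and base point free. So there is a finite morphism $\pi\colon\Sigma\to\PP^2$
with $\pi^*\OO(1)\simeq\OO_\Sigma(F)$. Let $\Gamma\subset\Sigma$ be an irreducible curve. Choose an effective divisor
$E\sim nM|_\Sigma$ none of whose components maps onto $\pi(\Gamma)$. The plane curve $\pi_*E$ has degree $E\cdot F=q$.
Thus $\pi^*\pi_*E-E$ is an effective divisor, linearly equivalent to $(qF-nM)|_\Sigma$, which does not contain
$\Gamma$. Hence $(qF-nM)\cdot\Gamma\ge0$.\\

\emph{Step 3.}
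\emph{We deduce the vanishing.}
By Step 2, the divisor
$$
D:=tF-aM=(t-qa)F+a(qF-M)
$$
is ample on $\Sigma$. We prove by descending induction on $i$ that $H^1(W_i,-D-unM)=0$ for all integers $u\ge0$.
On $\Sigma$ this is Mumford's vanishing theorem for ample divisors on normal surfaces \cite{Mumford-path}. If it
holds on $W_{i+1}$, then the maps
$$
H^1(W_i,-D-(u+1)nM)\to H^1(W_i,-D-unM)
$$
are surjective for all $u\ge0$. Their sources vanish for $u\gg0$ by the Enriques-Severi-Zariski lemma
\cite[III, Corollary 7.8]{Hartshorne}. So the statement holds on $W_i$. The case $i=u=0$ is the lemma.
\end{proof}

\subsection{Proofs of \ref{t-main}, \ref{t-two} and \ref{c-small}}

\begin{proof}(of Theorems \ref{t-main} and \ref{t-two})
By Lemma \ref{l-package}(1) it is enough to prove the ampleness statement. We use the notation of \ref{ss-flag}.
We will show, by descending induction on $j$, that there is a bounded integer $k_j\ge0$ such that $L+k_jF$ is ample
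on $X_j$. The case $j=0$ is what we want.

If $e>0$, then we start at $j=b$ with $k_b=0$. If $e=0$, then $X_{b-1}$ is a curve on which $L$ has degree
$s_1\ge-c$, and we start at $j=b-1$ with $k_{b-1}=c+1$. From now on we assume that $k_{j+1}$ has been found, and we
put $n=\dim X_j$. By our choice of starting point, $n\ge2$.\\

\emph{Step 1.}
\emph{We reduce the induction step to a bound on a first cohomology group.}
By \eqref{e-adjunction}, the divisor
$$
-(K_{X_{j+1}}+\Delta_{j+1})+(k_{j+1}+j+1)F
$$
is ample on $X_{j+1}$. Apply Lemma \ref{l-package} to the connected components of $X_{j+1}$, with $k_{j+1}+j+1$ in
place of $k$. Let $l,p,v,\alpha$ be the resulting numbers. Put
$$
u=l-j-1>0,\qquad N=L+uF.
$$
Then
$$
N|_{X_{j+1}}\sim_\Q-(K_{X_{j+1}}+\Delta_{j+1})+lF,\qquad N|_{X_j}\sim_\Q-(K_{X_j}+\Delta_j)+(l-1)F.
$$
So conditions (a) and (b) of Proposition \ref{p-extension} hold for $(X_j,\Delta_j)\to Z_j$ and $G=X_{j+1}$, with
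$l-1$ in place of $l$. Suppose that we can find a bounded $h$ with
\begin{equation}\label{e-goal}
h^1(X_j,mN)\le hm^n\quad\mbox{for all sufficiently divisible $m$.}
\end{equation}
Then the proposition gives a bounded $k_j$ such that $-(K_{X_j}+\Delta_j)+k_jF$ is ample. By \eqref{e-adjunction},
$L+k_jF$ is then ample on $X_j$ as well. It remains to prove \eqref{e-goal}.\\

\emph{Step 2.}
\emph{We bound $h^0(X_j,mN)$ using the instability.}
Since $\tau\le c$ and bigness is an open condition, $L-cF$ is not big on $X_{b-1}$. As $L+aF$ is ample for $a\gg0$,
it follows that $L-(c+1)F$ is not pseudo-effective on $X_{b-1}$. Take $m$ with $mL$ Cartier and put
$D=m(L-(c+1)F)$. Then $H^0(X_{b-1},D-tF)=0$ for all $t\ge0$.

The same vanishing holds on $X_i$ for every $i\le b-1$. Indeed, if it holds on $X_{i+1}$, then by
\eqref{e-restriction} the space $H^0(X_i,D-tF)$ is independent of $t\ge0$, and it is zero for $t\gg0$.

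In particular $H^0(X_j,D)=0$. Since $D=mN-m(u+c+1)F$, the sequences \eqref{e-restriction} give
$$
h^0(X_j,mN)\le\sum_{t=0}^{m(u+c+1)-1}h^0(X_{j+1},mN-tF)\le m(u+c+1)\,h^0(X_{j+1},mN).
$$
Now $X_{j+1}$ has at most $r$ components, and on each of them $N$ is ample of volume at most $v$. Hence, for
sufficiently divisible $m$,
$$
h^0(X_j,mN)\le(u+c+1)(rv+1)\,m^n.
$$

\emph{Step 3.}
\emph{We prove \eqref{e-goal} when $s_i\ge-c$ for $1\le i\le\dim Z_j$.}
We have $n=e+b-j$ and $s_0>0$, so
$$
(N|_{X_j})^n=(L+uF)^n\cdot F^j=\sum_{i=0}^{b-j}\binom niu^i\,s_{b-j-i}\ge-c(1+u)^d.
$$
By asymptotic Riemann-Roch, $-\chi(X_j,mN)\le(c(1+u)^d+1)m^n$ for sufficiently divisible $m$. Together with Step 2
and Lemma \ref{l-higher}, this gives \eqref{e-goal} with
$$
h=(u+c+1)(rv+1)+c(1+u)^d+1.
$$
This completes the proof of Theorem \ref{t-main}. It also covers those steps of the induction for Theorem \ref{t-two}
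in which $\dim Z_j\le2$.\\

\emph{Step 4.}
\emph{We prove \eqref{e-goal} when $\dim Z_j\ge3$ and no prime divisor on $X$ is exceptional over $Z$.}
By Lemma \ref{l-fibre-dim}, Lemma \ref{l-ES} applies both to $X_j\to Z_j$ and to $X_{j+1}\to Z_{j+1}$.

First apply it on $X_j$. Choose an integer $a_0$, not necessarily bounded, such that $N+a_0F$ is ample on $X_j$.
For sufficiently divisible $m$ we can take $M=m(N+a_0F)$ and $a=1$. This shows that $H^1(X_j,mN-tF)=0$ for $t\gg0$.
So \eqref{e-restriction} gives
\begin{equation}\label{e-sum}
h^1(X_j,mN)\le\sum_{t\ge0}h^1(X_{j+1},mN-tF).
\end{equation}

Next apply it on $X_{j+1}$ with $M=pN$ and $a=\frac mp$. By Lemma \ref{l-package}(3), the number $q$ is at most
$Q:=(dp)^dv$. Hence the terms of \eqref{e-sum} with $t>Qm$ are zero.

To estimate the other terms we restrict once more. We may assume that $H^1(X_{j+1},mN)=0$, because $N$ is ample on
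$X_{j+1}$. Then \eqref{e-restriction}, applied to $X_{j+2}\subset X_{j+1}$, gives
$$
h^1(X_{j+1},mN-tF)\le\sum_{i=0}^{t-1}h^0(X_{j+2},mN-iF)\le t\,h^0(X_{j+2},mN).
$$
By Lemma \ref{l-package}(3) again, $N$ has volume at most $v$ on $X_{j+2}$. So
$h^0(X_{j+2},mN)\le(v+1)m^{n-2}$ for sufficiently divisible $m$. Substituting in \eqref{e-sum},
$$
h^1(X_j,mN)\le(v+1)m^{n-2}\sum_{t=0}^{Qm}t\le(v+1)Q^2m^n.
$$
This is \eqref{e-goal}, and the proof of Theorem \ref{t-two} is complete.
\end{proof}

\begin{proof}(of Corollary \ref{c-small})
If $d\le2$, then $X=Z$, so we assume $d\ge3$. We check the hypotheses of Theorem \ref{t-two}, with $\Delta=0$, $b=d$
and $e=0$. There are no exceptional divisors because the contraction is small. By Lemma \ref{l-fibre-dim}, the
birational morphism $S:=X_{d-2}\to Z_{d-2}$ is finite, so it is an isomorphism. Thus $F$ embeds $S$ as a normal surface
of degree $\rho:=A^d\le r$, and the genus $g$ of its hyperplane section $X_{d-1}$ is bounded. Hence
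$$
s_1=2-2g+(d-1)\rho\quad\mbox{and}\quad\tau=\frac{s_1}\rho
$$
are bounded, and so is $K_S\cdot F=2g-2-\rho$.

The surfaces $S$ form a bounded family, so they have resolutions $S'$ lying in finitely many smooth projective
families. Since the exceptional locus of $S'\to S$ is negative definite, $K_S^2\ge K_{S'}^2$. So $K_S^2$ is bounded
from below, and therefore so is
$$
s_2=(-K_S+(d-2)F|_S)^2.
$$
Now apply Theorem \ref{t-two}.
\end{proof}


\section{\bf Fibrations with K-stable general fibres}

\subsection{Stability thresholds}
Let $\delta(V,\Delta_V)$ denote the stability threshold of a klt log Fano pair \cite{FO}\cite{BJ}. We use three
known facts.
\begin{itemize}
\item The pair is K-stable if and only if $\delta(V,\Delta_V)>1$ \cite{FO}\cite{BJ}\cite{LXZ}.

\item In a $\Q$-Gorenstein family of klt log Fano pairs over a normal variety, the stability threshold of the fibres is
lower semicontinuous in the Zariski topology \cite{BL}.

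\item The following nefness theorem holds.
\end{itemize}

\begin{thm}[{\cite[Theorem 1.20]{CP}}]\label{t-CP}
Let $(W,\Delta_W)$ be a normal projective pair of dimension $e+1$ with a contraction onto a smooth curve $C$. Suppose
that $L_0=-(K_{W/C}+\Delta_W)$ is $\Q$-Cartier and ample over $C$. Suppose also that a very general log fibre
$(V,\Delta_V)$ is klt with $\delta:=\delta(V,\Delta_V)>1$. Let $\lambda=-L_0^{e+1}$ be the CM degree. Then
$$
L_0+\frac{\delta}{\delta-1}\cdot\frac{\lambda}{(e+1)(L_0|_V)^e}\,V
$$
is nef.
\end{thm}

\begin{lem}\label{l-gap}
Fix $d,\epsilon,\RR$ as in \ref{d-fib}. There is $\gamma>0$ such that $\delta(V,\Delta_V)\ge1+\gamma$ for every
K-stable $\epsilon$-lc log Fano pair $(V,\Delta_V)$ of dimension at most $d$ whose non-zero coefficients lie in $\RR$.
\end{lem}
\begin{proof}
By Lemma \ref{l-package}, applied over a point, these pairs are log bounded and have bounded Cartier index. After
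stratifying the parameter spaces and taking finite covers of the strata, they are fibres of finitely many
$\Q$-Gorenstein families of klt log Fano pairs over smooth varieties. On each base the sets $\{\delta>1+\frac1i\}$,
for $i=1,2,\dots$, form an increasing sequence of open subsets, whose union is the K-stable locus. The sequence
stabilises because the base is Noetherian.
\end{proof}

\subsection{Proof of \ref{t-K-stable}}

\begin{proof}(of Theorem \ref{t-K-stable})
In view of Theorems \ref{t-main} and \ref{t-two}, it is enough to bound $\tau$ from above using only $s_1\ge-c$.
In the notation of \ref{ss-flag}, put $(W,\Delta_W)=(X_{b-1},\Delta_{b-1})$ and $C=Z_{b-1}$. Let $(V,\Delta_V)$ be a
very general log fibre of $W\to C$.\\

\emph{Step 1.}
\emph{We bound the CM degree of $(W,\Delta_W)\to C$.}
The smooth curve $C$ has degree $\rho=A^b\le r$, so its genus $g$ is bounded. By \eqref{e-adjunction},
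$$
L_0:=-(K_{W/C}+\Delta_W)\equiv(L+aF)|_W,\quad\mbox{where}\quad a=\frac{2g-2}\rho-(b-1).
$$
By Lemma \ref{l-package}, applied to $V$ over a point, the volume $\nu=(L|_V)^e$ is bounded from above and away from
zero. Hence
$$
\lambda=-L_0^{e+1}=-s_1-(e+1)a\rho\nu
$$
is bounded from above.\\

\emph{Step 2.}
\emph{We bound the instability.}
By Lemma \ref{l-gap} we have $\frac\delta{\delta-1}\le1+\frac1\gamma$ for $\delta=\delta(V,\Delta_V)$. Since
$F|_W\equiv\rho V$, Theorem \ref{t-CP} and Step 1 show that $L+k'F$ is nef on $W$ for a bounded natural number $k'$.
By \eqref{e-adjunction} and \ref{ss-conventions}, the divisor $-(K_W+\Delta_W)+(k'+d)F$ is then ample.
Proposition \ref{p-converse} now bounds the instability $\tau_W$ of the fibration $(W,\Delta_W)\to C$. Finally,
\eqref{e-adjunction} gives $\tau=\tau_W+b-1$, so $\tau$ is bounded from above.
\end{proof}


\end{document}
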